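\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notations}[theorem]{Notations}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BV}{\mathbb{V}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\GA}{\mathrm{GA}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\ev}{\varepsilon}
\newcommand{\spn}[1]{\langle #1\rangle}

\title{Rectification of Embedded Affine Spaces\\ below the Stable Range}
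\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract:} {\it
Let $k$ be an infinite field and let $f:\BA^d\to\BA^N$ be a closed embedding over $k$. The Embedding Problem asks whether $f$ is rectifiable, that is, whether some polynomial automorphism of $\BA^N$ makes $f$ linear. This is known to hold when $N\geq 2d+2$. We prove that it holds when
$$N=2d+1\ \text{ and }\ d\geq 2,\qquad\text{and also when}\qquad 2N\geq 3d+6.$$
We further prove that, for $N\geq d+3$, every $f$ becomes rectifiable in $\BA^{N+3}$. Hence five additional coordinates suffice to rectify any embedding of affine spaces, whatever $d$ and $N$ are.}

\section{Introduction}

In what follows, $k$ is an infinite field of arbitrary characteristic, $A=k[x_1,\ldots,x_d]$ and $X=\Spec A=\BA^d$. A closed embedding $X\to\BA^N$ is the same as a tuple $f=(f_1,\ldots,f_N)$ with $k[f_1,\ldots,f_N]=A$.

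We study the following question, which is one of the eight problems on affine space in Kraft's list \cite{Kr}.

\begin{question}[Embedding Problem]\label{embQ}
Let $f:\BA^d\to\BA^N$ be a closed embedding. Is $f$ {\bf rectifiable}? In other words, is there a polynomial automorphism $\alpha$ of $\BA^N$ with $\alpha(f)=(x_1,\ldots,x_d,0,\ldots,0)$?
\end{question}

Some restriction on $(d,N)$ is necessary. Shastri's polynomial knots \cite{Sh} give embeddings $\BA^1\to\BA^3$ that are not rectifiable over $\mathbb{R}$. Non-rectifiable hypersurfaces over $\mathbb{C}$ have recently been announced in \cite{O}. On the affirmative side, Abhyankar--Moh and Suzuki \cite{AM,Su} settled $(d,N)=(1,2)$ in characteristic zero. Craighero, Jelonek, Kaliman, Nori and Srinivas \cite{C,J,K1,Sr} settled the {\it stable range} $N\geq 2d+2$, in which a general projection to $\BA^{N-1}$ is still an embedding. To our knowledge, no other pair with $0<d<N$ was known to have an affirmative answer; see \cite{Le,WW} for recent accounts. For $N=2d+1$ and $k=\mathbb{C}$, Kaliman \cite{K2} and Feller--Stampfli \cite{FS} showed that $f$ can be rectified by a {\it holomorphic} automorphism.

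Our main results are as follows. Let $f:\BA^d\to\BA^N$ be a closed embedding over $k$.
\begin{enumerate}
\item (See Theorem \ref{border}.) If $N=2d+1$ and $d\geq 2$, then $f$ is rectifiable. By Shastri's examples, the condition $d\geq2$ cannot be removed.
\item (See Theorem \ref{meta}.) If $2N\geq 3d+6$, then $f$ is rectifiable.
\item (See Theorem \ref{stable}.) If $N\geq d+3$, then $(f,0,0,0):\BA^d\to\BA^{N+3}$ is rectifiable. Consequently every $f$ is rectifiable in $\BA^{\max(N+3,\,d+6)}$.
\end{enumerate}
Thus the codimension that guarantees rectifiability drops from $d+2$ to $\lceil d/2\rceil+3$. For a hypersurface, the third result needs five additional coordinates, where the stable range needs $d+1$.

The guiding idea is taken from the work of Mandal and Mishra on homotopy obstructions \cite{MM}. They show that a polynomial homotopy on their quadric is induced by a path in the orthogonal group \cite[Theorem 3.1]{MM}. With the help of a moving lemma, they then pass from triviality up to homotopy to actual generators of an ideal. We follow the same plan for generators of an algebra. Every embedding of $\BA^d$ is homotopic to a linear one, and the task is to realize this homotopy by automorphisms of $\BA^N$.

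The Lindel type theorem used in \cite{MM} is not available for polynomial automorphisms, so the realization is done by hand. We first realize the homotopy over open sets $\{b\neq 0\}$ of the {\it source}. These local solutions can be patched if the functions used in the patching are polynomials in coordinates of the {\it target} which the local solutions leave fixed. Three spare coordinates are enough for this, which gives (3). For (1) and (2) there is no spare coordinate. There we use a moving lemma for double point schemes to turn one of the given coordinates into a variable of $A$ over which the patching can be done.

Several ingredients come from earlier work. Lemma \ref{dilation} and Theorem \ref{patch} are instances of Quillen's patching argument \cite{Q}, which Bass, Connell and Wright \cite{BCW} applied to polynomial automorphisms. The change of variables that produces a monic polynomial in Section \ref{secStable} is the familiar one from the solution of Serre's problem \cite{La}. Chains of birational projections appear in the work of Mella and Polastri on Cremona equivalence \cite{MP}. Changing one coordinate at a time, while controlling the double points of the others, is the method of Gromov and Eliashberg \cite{GE}. Sz\H{u}cs \cite{Sz} used it to reprove Haefliger's embedding theorem \cite{H}.

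The article is arranged as follows. Section \ref{secFound} introduces double point schemes. Section \ref{secHom} contains the patching theorem and a way to connect two tuples by finite projections. In Section \ref{secStable} we prove (3). Section \ref{secMove} establishes the moving lemma, and Section \ref{secMain} proves (1) and (2).

\section{Foundations on Double Points}\label{secFound}

This section fixes notation and relates the subalgebra generated by a tuple to its double points.

\begin{notations}\label{nota}
For a ring $R$, let $\GA_M(R)$ be the group of polynomial automorphisms of $\BA^M_R$. For $M$-tuples $F,F'$ in an $R$-algebra, write $F\sim_R F'$ if $F'=\alpha(F)$ for some $\alpha\in\GA_M(R)$. We omit $R$ when $R=k$. The $k$-span of the entries of $F$ is $\spn{F}$. We use two elementary facts freely.
\begin{enumerate}
\item If $h-h'\in R[P]$ for a tuple $P$, then $(P,h)\sim_R(P,h')$.
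\item Two $M$-tuples with the same span differ by an element of $\GL_M(k)$.
\end{enumerate}
A tuple $F$ in a polynomial ring $R[x]=R[x_1,\ldots,x_r]$ is an {\bf embedding over $R$} if $R[F]=R[x]$. It is {\bf rectifiable over $R$} if $F\sim_R(x,0)$. This does not depend on the choice of the variables $x$. An element of $A$ is a {\bf variable} if it belongs to a system of $d$ generators of the $k$-algebra $A$.

Points, fibers and dimensions are taken over an algebraic closure $\bar k$. A {\bf general} point of a vector space, a projective space or $\GL_M$ is a $k$-point of a suitable dense open subset over $\bar k$. Such points exist because $k$ is infinite.

We also use the standard {\bf dimension count}. Let $\BV$ be a vector space and let $I\subseteq\BV\times Y$ be constructible. If all fibers of $I\to Y$ have codimension at least $c$ in $\BV$, then the general fiber of $I\to\BV$ has dimension at most $\dim Y-c$. A set of negative dimension is empty.
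\end{notations}

\begin{definition}\label{hilb}
Let $\CH$ be the Hilbert scheme of subschemes of length two in $X$. It is smooth and irreducible of dimension $2d$. Let
$$\CH\xleftarrow{\ \rho\ }W\xrightarrow{\ \ev\ }X$$
be the universal family, so that $\rho$ is finite and flat of degree two. Recall that $W$ is the blow-up of $X\times X$ along the diagonal, and that $\ev$ is induced by the first projection. In particular, $\ev$ is smooth with irreducible fibers of dimension $d$.

Define a line bundle $\CL$ on $\CH$ by the locally split exact sequence
\begin{equation}\label{defL}
0\to\CO_{\CH}\to\rho_*\CO_W\to\CL\to0 .
\end{equation}
For $h\in A$, let $\delta h$ be the image of $\ev^*h$ in $H^0(\CH,\CL)$. It vanishes at a point $[Z]$ exactly when $h|_Z$ is a constant. For a tuple $P$ in $A$, put
$$
\begin{array}{l}
G(P)=\text{the subscheme of $\CH$ cut out by the $\delta h$, for $h$ an entry of $P$},\\[1mm]
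D(P)=\ev\big(\rho^{-1}G(P)\big)\subseteq X .
\end{array}
$$
We call $G(P)$ the {\bf double point scheme} of $P$. The set $D(P)$ consists of the points lying on some subscheme of length two on which $P$ is constant.
\end{definition}

Let $V\subseteq A$ be a subspace. If $k[V]=A$, then $\delta V$ generates $\CL$. If $k[u,V]=A$, then $\delta V$ generates $\CL$ along $G(u)$.

\begin{lemma}\label{conductor}
Suppose $A$ is finite over $S=k[P]$, and let $\fc=\{a\in A: aA\subseteq S\}$ be the conductor. Then $D(P)$ is the zero set of $\fc$. If $b\in A$ is nonzero and vanishes on $D(P)$, then $A_b=S[b,b^{-1}]$.
\end{lemma}

\begin{proof}
The conductor commutes with field extension, so for the first assertion we may assume $k=\bar k$. The zero set of $\fc$ is the preimage of the support of the finite $S$-module $A/S$. By Nakayama's lemma, a maximal ideal $\mathfrak n$ of $S$ lies in this support exactly when $\dim_k A/\mathfrak nA\geq2$. Every point of such a fiber lies on a subscheme of length two of the fiber. This proves the first assertion.

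If $b$ vanishes on $D(P)$, then $b^e\in\fc$ for some $e$. Every $a\in A$ is then $b^{-e}(b^ea)$ with $b^ea\in S$.
\end{proof}

\begin{lemma}\label{descent}
Suppose $A$ is finite over $S=k[F]$ and $\ev:\rho^{-1}G(F)\to X$ is a closed embedding. If $h\in A$ and $\delta h$ vanishes on the scheme $G(F)$, then $h\in S$.
\end{lemma}

\begin{proof}
We may assume $k=\bar k$. We first show that the fibers of $F$ have length at most two. Otherwise some fiber contains a subscheme $Z$ of length three. Unless $Z\cong\Spec k[a]/(a^3)$, it contains two distinct subschemes of length two through a common point. This contradicts the injectivity of $\ev$ on $\rho^{-1}G(F)$. If $Z=\Spec k[a]/(a^3)$, then $a(a-\eta)=0$ defines a nonconstant flat family of subschemes of $Z$ over $k[\eta]/(\eta^2)$, with the section $a=0$. This is a nonzero tangent vector to $\rho^{-1}G(F)$ killed by $\ev$, again a contradiction.

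By Nakayama's lemma, $A/S$ is therefore a locally cyclic $S$-module. Its annihilator is the conductor $\fc$, so it is an invertible $S/\fc$-module. Hence $A/\fc$ is locally free of rank two over $S/\fc$. The closed subscheme $\Spec (A/\fc)\subseteq\Spec (S/\fc)\times X$ is thus classified by a morphism $\kappa:\Spec(S/\fc)\to\CH$.

By (\ref{defL}), we have $\kappa^*\CL=A/S$, and $\kappa^*\delta a$ is the class of $a$, for every $a\in A$. The entries of $F$ lie in $S$, so $\kappa$ factors through $G(F)$. Therefore $\kappa^*\delta h=0$, which says $h\in S$.
\end{proof}

\section{Homotopy and Equivalence}\label{secHom}

We begin with the standard homotopy from an embedding to its linear part.

\begin{lemma}\label{alexander}
Let $R$ be a field or a principal ideal domain, and let $F\in R[x]^M$ be an embedding over $R$ with $F(0)=0$. Then $F_t(x)=t^{-1}F(tx)$ is an embedding over $R[t]$. Its value at $t=1$ is $F$, and its value at $t=0$ is rectifiable over $R$.
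\end{lemma}

\begin{proof}
Write $x=Q(F)$ for a polynomial map $Q$. Then $Q(0)=0$, so $t^{-1}Q(ty)$ is a polynomial map over $R[t]$, and it sends $F_t$ to $x$. At $t=0$ we find that $F_0$ is linear and that its matrix has a left inverse. Over $R$, such a matrix can be completed to an invertible one.
\end{proof}

\begin{lemma}\label{dilation}
Let $R$ be a domain, $0\neq b\in R$ and $\alpha(t)\in\GA_M(R_b[t])$. Then for all large $e$,
$$\alpha(t+b^es)\circ\alpha(t)^{-1}\in\GA_M(R[t,s]).$$
\end{lemma}

\begin{proof}
The automorphism $\alpha(t+s)\circ\alpha(t)^{-1}$ and its inverse are congruent to the identity modulo $s$. Replacing $s$ by $b^es$ clears all denominators in both.
\end{proof}

\begin{theorem}\label{patch}
Let $R$ be a principal ideal domain and let $F\in R[x]^M$ be an embedding over $R$. Suppose the nonzero $b\in R$ for which $F$ is rectifiable over $R_b$ generate the unit ideal. Then $F$ is rectifiable over $R$.
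\end{theorem}

\begin{proof}
After a translation, $F(0)=0$. Suppose $F=\alpha(x,0)$ with $\alpha\in\GA_M(R_b)$. Then $\alpha(0)=0$, so $\alpha_t(y)=t^{-1}\alpha(ty)$ lies in $\GA_M(R_b[t])$, and $F_t=\alpha_t(x,0)$. By Lemma \ref{dilation}, $F_t\sim_{R[t,s]}F_{t+b^es}$ for large $e$. Hence $F_\tau\sim_RF_{\tau'}$ whenever $\tau,\tau'\in R$ are congruent modulo $b^e$.

Write $1=\sum b_i^es_i$ with finitely many such $b_i$ and $e$ large. Passing through the partial sums gives $F_0\sim_RF_1=F$. Now apply Lemma \ref{alexander}.
\end{proof}

To produce local equivalences, we exchange the entries of a tuple one at a time. The next definition ensures that the remaining entries always define a finite map.

\begin{definition}\label{ladder}
Let $n>d$. A {\bf ladder of width $n$} is a finite sequence $(V_i)$ of finite dimensional subspaces of $A$, indexed by consecutive integers, such that:
\begin{enumerate}
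\item $A$ is finite over each $k[V_i]$;
\item any $n$ consecutive terms either are equal, or take two values, one of which is a hyperplane in the other.
\end{enumerate}
Put $\BV=\prod V_i$. For $z=(z_i)\in\BV$, the {\bf windows} and the {\bf blocks} of $z$ are, respectively, the tuples
$$P_j=(z_j,\ldots,z_{j+n-1})\qquad\text{and}\qquad \widehat P_j=(z_j,\ldots,z_{j+n}).$$

Suppose $A$ is finite over $k[V]$ and over $k[V']$, where $V,V'$ are finite dimensional. Go up from $V$ to $V+V'$ and then down to $V'$, one dimension at a time, and repeat each space $n+1$ times. We call the result a {\bf ladder from $V$ to $V'$}. Each of its terms contains $V$ or $V'$.
\end{definition}

\begin{lemma}\label{exchange}
Let $(V_i)$ be a ladder of width $n>d$.
\begin{enumerate}
\item For general $z\in\BV$, the ring $A$ is finite over $k[P_j]$ for every window $P_j$.
\item Let $A'\supseteq A$ be an algebra over a ring $R$. If $A'=R[P_j]$ for all $j$ with $i<j\leq i'$, then $\widehat P_i\sim_R\widehat P_{i'}$.
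\end{enumerate}
\end{lemma}

\begin{proof}
By Noether normalization, if $A$ is finite over $k[V]$, then it is finite over the algebra generated by $d$ general elements of $V$. This proves (1) for a window that involves only one space.

Suppose the window involves $V'$ and the kernel $V$ of a nonzero linear form $\ell$ on $V'$. Fix an index $i_0$ of the window with $V_{i_0}=V'$. For the other indices $i$ of the window, put
$$z_i'=z_i-\frac{\ell(z_i)}{\ell(z_{i_0})}\,z_{i_0}\in V.$$
The rational map $z\mapsto(z_i')\in V^{n-1}$ is dominant, and $n-1\geq d$. So for general $z$, the ring $A$ is finite over the algebra generated by the $z_i'$, which lies in $k[P_j]$.

For (2), note that $\widehat P_{j-1}=(z_{j-1},P_j)\sim_R(P_j,z_{j+n})=\widehat P_j$.
\end{proof}

\section{Homotopy and Stable Rectification}\label{secStable}

In this section we realize the homotopy of Lemma \ref{alexander}, composed with a translation of the source, using three spare coordinates.

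\begin{theorem}\label{stable}
Let $f:\BA^d\to\BA^N$ be a closed embedding with $N\geq d+3$. Then $(f,0,0,0):\BA^d\to\BA^{N+3}$ is rectifiable.
\end{theorem}

\begin{proof}
We may assume $f(0)=0$. Let $B=k[w_1,\ldots,w_d,t]$, $Y=\Spec B$ and $F=t^{-1}f(tw)$. By Lemma \ref{alexander}, $k[t,F]=B$. We apply Sections \ref{secFound} and \ref{secHom} with $B$ in place of $A$.

Put $n=N-1>\dim Y$. Take a ladder of width $n$ from $\spn{t,F}$ to $\spn{t,w}$. All its terms generate $B$. For general $z\in\BV$, the first block has the same span as $F$ modulo $kt$, and the last block has the same span as $w$ modulo $kt$. So these blocks are equivalent over $k[t]$ to $F$ and to $(w,0)$, respectively. Put
$$\Sigma_z=\bigcup_jD(t,P_j)\subseteq Y.$$
For general $z$, this set is closed and defined over $k$, by Lemmas \ref{exchange}(1) and \ref{conductor}.

\medskip\noindent{\it Step 1: a given line in $Y$ misses $\Sigma_z$ for general $z$.}
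Consider the subschemes of length two that lie in a fiber of $t$ and meet the line. They form a family of dimension at most $d+1$. For each of them, being contracted by $P_j$ imposes $n$ independent linear conditions on $z$. As $n>d+1$, the dimension count applies.

\medskip\noindent{\it Step 2: a change of variables.}
The set $\{(z,y):y\in\Sigma_z\}\subseteq \BV\times Y$ is constructible, and by Step 1 it is not dense. So it lies in the zero set of a nonzero polynomial $\Phi(z;w,t)$ over $\bar k$. Let $\Phi_{\rm top}$ be the homogeneous part of $\Phi$ of highest degree in $(w,t)$. Choose $v\in k^d$ such that $\Phi_{\rm top}(z;v,1)$ is a nonzero polynomial in $z$. Put $x=w-tv$, so that $B=A[t]$, and write
$$H_t(x)=F(x+tv,t).$$
For general $z$, the leading coefficient of $\Phi(z;x+tv,t)$ with respect to $t$ is a nonzero constant. Hence the projection $x:\Sigma_z\to X$ is finite, and its image is closed. By Step 1, for any given $a\in X$, this image misses $a$ for general $z$. It follows that there are nonzero $b_1,\ldots,b_r\in A$ generating the unit ideal, each of which vanishes on $\Sigma_z$ for some general $z$.

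\medskip\noindent{\it Step 3: local realization.}
Let $b$ be one of the $b_i$, with its $z$. Let $T$ be a new indeterminate, and make $B_b$ an algebra over $R=k[T,T^{-1},t]$ by $T\mapsto b$. By Lemma \ref{conductor}, $B_b=R[P_j]$ for all $j$. By Lemma \ref{exchange}(2),
$$H_t\sim_R(w,0)\sim_R(x,0).$$
So there is $\alpha(T,t)\in\GA_N(R)$ with $H_t=\alpha(b,t)(x,0)$. By Lemma \ref{dilation}, for large $e$ the automorphism
$$\beta(T,t,s)=\alpha(T,t+T^es)\circ\alpha(T,t)^{-1}$$
lies in $\GA_N(k[T,t,s])$. It satisfies
\begin{equation}\label{betaEq}
\beta(b,t,s)(H_t)=H_{t+b^es}\qquad\text{in }A[t,s]^N.
\end{equation}

\medskip\noindent{\it Step 4: patching.}
For $\tau\in A$, let $H_\tau\in A^N$ be the result of substituting $t=\tau$. Since $k[t,H_t]=A[t]$, we have $k[\tau,H_\tau]=A$. Therefore $(H_\tau,\tau,0,0)\sim(H_\tau,\tau,b,\sigma)$ for all $\tau,\sigma\in A$. The map
$$(y,t,T,s)\longmapsto\big(\beta(T,t,s)(y),\ t+T^es,\ T,\ s\big)$$
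is an automorphism of $\BA^{N+3}$. By (\ref{betaEq}), it carries $(H_\tau,\tau,b,\sigma)$ to $(H_{\tau'},\tau',b,\sigma)$, where $\tau'=\tau+b^e\sigma$. Hence
$$(H_\tau,\tau,0,0)\sim(H_{\tau'},\tau',0,0).$$
Write $1=\sum b_i^e\sigma_i$ with $e$ large, and let $\tau$ run through the partial sums. We obtain
$$(H_0,0,0,0)\sim(H_1,1,0,0)\sim\big(f(x+v),0,0,0\big).$$
The left side is rectifiable by Lemma \ref{alexander}. Since $x+v$ is a system of variables of $A$, the theorem follows.
\end{proof}

\begin{corollary}
Every closed embedding $\BA^d\to\BA^N$ becomes rectifiable in $\BA^{\max(N+3,\,d+6)}$.
\end{corollary}

\begin{proof}
Append zeros until the codimension is at least three, and apply Theorem \ref{stable}.
\end{proof}

\section{The Moving Lemma}\label{secMove}

In this section $d\geq2$. We show that, when windows are long enough, a linear projection $X\to\BA^{d-1}$ embeds the double points of all windows at once. A variable of $A$ can then be prescribed on them.

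\begin{definition}
For a direction $v\in\BP^{d-1}$, let $p_v:X\to X/v\cong\BA^{d-1}$ be the linear projection. Let $\CE$ be the variety of pairs $(v,E)$, where $E\subseteq W$ is a subscheme of length two contained in a fiber of $p_v\circ\ev$.

More precisely, the spaces $X/v$ form a vector bundle over $\BP^{d-1}$, whose total space has dimension $2d-2$. The natural map from $\BP^{d-1}\times W$ to this total space is smooth, with irreducible fibers of dimension $d+1$. Then $\CE$ is its relative Hilbert scheme of two points. So $\CE$ is irreducible, and
$$\dim\CE=(2d-2)+2(d+1)=4d.$$

Restricting $\rho^*\delta h$ to $E$ defines a linear map $\delta_E$ from $A\otimes\bar k$ to the two dimensional space $H^0(E,\rho^*\CL)$. For a finite dimensional subspace $V\subseteq A$, write $\delta_EV$ for the image of $V\otimes\bar k$, and put
$$\CE(V)=\{(v,E)\in\CE:\ \dim\delta_EV\leq1\}.$$
This is a closed subset, and $\CE(V')\subseteq\CE(V)$ if $V\subseteq V'$.
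\end{definition}

\begin{lemma}[Moving Lemma]\label{moving}
Let $f\in A^M$ be an embedding. Then there is $f'\sim f$ with
$$\dim\CE(\spn{f'})\leq\max(2d,\ 4d+1-M).$$
\end{lemma}

\begin{proof}
Let $\CE^0\subseteq\CE$ be the closed set where $E$ is a fiber of $\rho$. Such a fiber is a subscheme of length two in $X$, and it determines $v$. So $\dim\CE^0=2d$. Put $\CB(f)=\CE(\spn{f})\setminus\CE^0$. Assuming $\CB(f)\neq\emptyset$, we find $f'\sim f$ with
\begin{equation}\label{drop}
\dim\CB(f')\leq\max\big(\dim\CB(f)-1,\ 4d+1-M\big).
\end{equation}
The lemma follows by repeating this step.

For $y_1,y_2\in\spn{f}$, put $U=\spn{y_1,\,y_2,\,y_1^2,\,y_1^3,\,y_1y_2}$.

\medskip\noindent{\bf Claim.} {\it A given point $(v,E)\notin\CE^0$ lies outside $\CE(U)$ for general $y_1,y_2$.}
\medskip

The condition is open, so it suffices to find one such pair over $\bar k$. Let $C=\CO(E)$ and $C'=\CO(E\times_{\CH}W)$. Then $C'$ is a quotient of $C\otimes A$, it is free of rank two over $C$, and $H^0(E,\rho^*\CL)=C'/C$. Since $f$ generates $A$, we can choose $y_1$ so that $1,y_1$ is a basis of $C'$. In $C'$, write
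$$y_1^2=\alpha+\beta y_1,\qquad y=a(y)+b(y)y_1\quad(y\in\spn{f}),$$
with coefficients in $C$. These coefficients determine the quotient $C'$. If they all belonged to $\bar k$, the map $E\to\CH$ would be constant, and $(v,E)$ would lie in $\CE^0$. So we can choose $y_2$ such that one of $\alpha$, $\beta$, $a=a(y_2)$, $b=b(y_2)$ is not in $\bar k$. In terms of the basis $y_1$ of $C'/C$, the five generators of $U$ map to
$$1,\quad b,\quad\beta,\quad\alpha+\beta^2,\quad a+b\beta.$$
These do not all lie in $\bar k$, so they span $C$. This proves the claim.

We also have $\CE(\spn{y_1,y_2})\neq\CE$ for general $y_1,y_2$. Indeed, let $E$ consist of the two points of $W$ given by independent tangent vectors $\xi_1,\xi_2$ at one point of $X$. Then $\delta_Ey=(dy(\xi_1),dy(\xi_2))$ in suitable bases, and this map is onto on $\spn{f}$. As $\CE$ is irreducible, $\dim\CE(\spn{y_1,y_2})\leq4d-1$.

Apply the claim to one point on each irreducible component of $\CB(f)$. After a general linear change of $f$, we may take $y_1=f_1$ and $y_2=f_2$, and assume
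$$\dim\big(\CB(f)\cap\CE(U)\big)<\dim\CB(f),\qquad\dim\CE(\spn{y_1,y_2})\leq4d-1.$$
For general $u_3,\ldots,u_M\in U$, put
$$f'=(f_1,\,f_2,\,f_3+u_3,\,\ldots,\,f_M+u_M)\sim f.$$
Observe that $\delta_E\spn{y_1,y_2}=0$ implies $\delta_EU=0$, because $C$ is a subring of $C'$. We bound $\CB(f')$ on $\CE(U)$ and off it.

If $(v,E)\in\CE(U)$, the observation gives $\delta_EU=\delta_E\spn{y_1,y_2}$. Hence $\delta_E\spn{f'}=\delta_E\spn{f}$. So $\CB(f')\cap\CE(U)=\CB(f)\cap\CE(U)$, which has dimension less than $\dim\CB(f)$.

If $(v,E)\notin\CE(U)$, then $\delta_E\spn{y_1,y_2}\neq0$. For $(v,E)$ to lie in $\CB(f')$, this space must be a line, and it must contain $\delta_E(f_i+u_i)$ for every $i\geq 3$. The first condition confines $(v,E)$ to a set of dimension at most $4d-1$. Since $\delta_E$ is onto on $U$, the second confines each $u_i$ to an affine hyperplane. By the dimension count,
$$\dim\big(\CB(f')\setminus\CE(U)\big)\leq4d-1-(M-2).$$
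This proves (\ref{drop}).
\end{proof}

\begin{proposition}\label{position}
Suppose $2m\geq3d+2$. Let $(V_i)$ be a finite sequence of finite dimensional subspaces of $A$, with
$$k[V_i]=A\qquad\text{and}\qquad\dim\CE(V_i)<m+d-1.$$
For $z\in\BV=\prod V_i$, let $P_j=(z_j,\ldots,z_{j+m-1})$ run over the windows of length $m$. Assume that, for general $z$, the ring $A$ is finite over every $k[P_j]$. Let $G$ be the scheme theoretic union of the $G(P_j)$, and let $\Gamma=\rho^{-1}G$.

Then for general $z$ there is $v\in\BP^{d-1}(k)$ such that $p_v\circ\ev:\Gamma\to\BA^{d-1}$ is a closed embedding.
\end{proposition}

\begin{proof}
For a subscheme $E\subseteq W$ of length two, let $E_i\subseteq E$ be the zero scheme of $\rho^*\delta z_i$. We first show that
\begin{equation}\label{lengths}
E\subseteq\Gamma\quad\Longrightarrow\quad\sum_i\len E_i\geq2m.
\end{equation}
If $E$ consists of two points, each of them contributes at least $m$. Suppose $E$ is supported at one point $w$. Among the windows $P_j$ with $\rho(w)\in G(P_j)$, let $I$ be the index set of the first and $I'$ that of the last. Then $E_i\neq\emptyset$ for $i\in I\cup I'$. An index $i\in I\cap I'$ belongs to every window between these two. So $\delta z_i$ vanishes on the scheme $G$ near $\rho(w)$, and $E_i=E$. The sum is therefore at least $|I\cup I'|+|I\cap I'|=2m$.

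Let $J\subseteq\BV\times\CE$ be the closed set where $\sum\len E_i\geq2m$. Fix $(v,E)\in\CE$. There are finitely many ways to choose subschemes $E_i'\subseteq E$ of total length at least $2m$. For each choice, the vanishing of $\rho^*\delta z_i$ on $E_i'$ is a linear condition on the factor $V_i$ alone.

If $(v,E)$ lies in no $\CE(V_i)$, these conditions have total codimension $\sum\len E'_i\geq2m$. In any case they have codimension at least $m$, because at least $m$ of the $E_i'$ are nonempty and each $\delta V_i$ generates $\CL$. Hence
$$\dim J-\dim\BV\leq\max\Big(4d-2m,\ \max_i\dim\CE(V_i)-m\Big)<d-1.$$
So the image of $J$ in $\BV\times\BP^{d-1}$ is not dense. Fix a general $z$. By (\ref{lengths}), for general $v$ no fiber of $p_v\circ\ev|_\Gamma$ contains a subscheme of length two. Thus every fiber is empty or a reduced point. In particular, $\dim\Gamma\leq d-1$.

It remains to check properness. The map $W\to X\times X$ is proper. It sends $\rho^{-1}G(P_j)$ into the closed set $\{P_j(x)=P_j(x')\}$, which is finite over $X$. So $\ev|_\Gamma$ is proper. Its image is closed of dimension at most $d-1$, so $p_v$ is finite on it for general $v$. Finally, a proper morphism whose fibers are empty or reduced points is a closed embedding.
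\end{proof}

\begin{corollary}\label{variable}
In the situation of Proposition \ref{position}, let $z$ be general. Then $G$ is affine. For any $g\in A$ and $\psi\in\CO(G)$, there is a variable $u$ of $A$ such that:
\begin{enumerate}
\item $\ev^*u=\ev^*g+\rho^*\psi$ on $\Gamma$;
\item $\delta u=\delta g$ on $G$;
\item $u-g\in k[F]$ for every tuple $F$ that contains a window $P_j$.
\end{enumerate}
\end{corollary}

\begin{proof}
The scheme $\Gamma$ is affine, and $\Gamma\to G$ is finite and surjective. So $G$ is affine by Chevalley's theorem.

Choose linear coordinates on $X$ with $p_v=(x_2,\ldots,x_d)$. By Proposition \ref{position}, the function $\ev^*(g-x_1)+\rho^*\psi$ on $\Gamma$ is the pullback of a polynomial $h(x_2,\ldots,x_d)$. Put $u=x_1+h$. Then $A=k[u,x_2,\ldots,x_d]$ and (1) holds. Assertion (2) follows from (\ref{defL}).

If $F$ contains a window, then $A$ is finite over $k[F]$ and $G(F)$ is a closed subscheme of $G$. Moreover $\ev|_\Gamma$ is a closed embedding, since $p_v\circ\ev|_\Gamma$ is one. So (3) follows from (2) and Lemma \ref{descent}.
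\end{proof}

\section{The Rectification Theorems}\label{secMain}

Both proofs end in the same way, which we record first.

\begin{lemma}\label{finish}
Let $(u,F)\in A^N$ be an embedding, where $u$ is a variable of $A$ and $N>d$. Put $R=k[u]$. Suppose the nonzero $b\in R$ with
$$F\sim_{R_b}(x_1,\ldots,x_d,0,\ldots,0)$$
generate the unit ideal. Then $(u,F)$ is rectifiable.
\end{lemma}

\begin{proof}
Write $A=R[x']$, where $x'$ consists of $d-1$ variables. Then $F$ is an embedding over $R$. Among $(N-1)$-tuples we have $(x,0)\sim(u,x',0)\sim_R(x',0)$. So Theorem \ref{patch} gives $F\sim_R(x',0)$. An element of $\GA_{N-1}(R)$ is an automorphism of $\BA^N$ that fixes the first coordinate. Hence $(u,F)\sim(u,x',0)$.
\end{proof}

\begin{theorem}\label{border}
Let $d\geq2$. Every closed embedding $f:\BA^d\to\BA^{2d+1}$ is rectifiable.
\end{theorem}

\begin{proof}
By Lemma \ref{moving}, we may assume $\dim\CE(\spn{f})\leq2d$. Let $F$ consist of $m=2d$ general elements of $\spn{f}$. Choose $g$ so that $(g,F)$ spans $\spn{f}$; then $f\sim(g,F)$. The ring $A$ is finite over $k[F]$. Since $d\geq2$, we have $2m\geq3d+2$ and $2d<m+d-1$. So Proposition \ref{position} applies to the single window $F$. Corollary \ref{variable}, with $\psi=0$, gives a variable $u$ with
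$$f\sim(g,F)\sim(u,F).$$

Now put $n=2d-1>d$. Take a ladder $(V_i)$ of width $n$ from $\spn{F}$ to $\spn{x_1,\ldots,x_d}$. For general $z$, the first block is equivalent to $F$ and the last block is equivalent to $(x,0)$.

The scheme $G(u)$ parametrizes the subschemes of length two in the fibers of $u$. So it has dimension $2d-1=n$, and its part over a given value $u=a\in\bar k$ has dimension $n-1$. Each $\delta V_i$ generates $\CL$ along $G(u)$, because $k[u,V_i]=A$. By the dimension count, for general $z$ every $G(u,P_j)$ is finite and has no point over $a$.

Hence there is $b\in R=k[u]$, with $b(a)\neq0$, that vanishes on every $D(u,P_j)$. By Lemmas \ref{exchange}(1) and \ref{conductor}, $A_b=R_b[P_j]$ for all $j$. By Lemma \ref{exchange}(2), $F\sim_{R_b}(x,0)$. Since $a$ was arbitrary, Lemma \ref{finish} applies.
\end{proof}

When $N\leq 2d$, the sets $D(u,P_j)$ can have positive dimension and meet every fiber of $u$. We therefore choose the ladders before $u$, and use the function $\psi$ to force these sets into two fibers.

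\begin{theorem}\label{meta}
Let $2N\geq3d+6$. Every closed embedding $f:\BA^d\to\BA^N$ is rectifiable.
\end{theorem}

\begin{proof}
For $d\leq 1$ we are in the stable range $N\geq 2d+2$ of \cite{Sr}, so assume $d\geq2$. Put $n=N-2$. Then $2n\geq3d+2$ and $n>d+1$.

\medskip\noindent{\it Step 1: a two-sided ladder.}
Apply Lemma \ref{moving} to $f\in A^N$, and rename the result $f$. Apply it also to the linear embedding $(x,0)\in A^{N-1}$, and call the result $F'$. Then $\CE(\spn{f})$ and $\CE(\spn{F'})$ both have dimension at most
$$\max(2d,\ 4d-n)<n+d-1.$$
Take a ladder $V_0,\ldots,V_{n+l}$ of width $n$ from $\spn{f}$ to $\spn{F'}$. Extend it to the left by $V_{-i}=V_{n+i}$ for $1\leq i\leq l$. The result is a ladder with $V_0=\cdots=V_n=\spn{f}$, which begins and ends with $n+1$ copies of $\spn{F'}$. Every term contains $\spn{f}$ or $\spn{F'}$. Together with Lemma \ref{exchange}(1), this shows that Proposition \ref{position} applies with $m=n$.

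Fix a general $z$, and let $F=\widehat P_0=(z_0,\ldots,z_n)$. Choose $g$ so that $(g,F)$ spans $\spn{f}$. Then
\begin{equation}\label{ends}
f\sim(g,F),\qquad\widehat P_{-l}\sim\widehat P_l\sim F'\sim(x,0).
\end{equation}
Since $2n>\dim\CH$, the dimension count also lets us assume that $G(P_j)\cap G(P_{j'})=\emptyset$ whenever the two windows have disjoint index sets.

\medskip\noindent{\it Step 2: two disjoint subschemes.}
Consider the closed subschemes
$$K^+=\bigcup_{j\geq1}G(g,P_j),\qquad K^-=\bigcup_{j\leq0}G(g,P_j)$$
of $G$. We claim that they are disjoint. Suppose a point lies in $G(g,P_j)\cap G(g,P_{j'})$ with $j\leq0<j'$. The index sets of the two windows must overlap. Their union is then the interval $[j,\,j'+n-1]$, which contains $[0,n]$. So the point lies in $G(g,F)$. But $G(g,F)$ is empty, because $(g,F)$ is an embedding.

\medskip\noindent{\it Step 3: the variable.}
The section $\delta g$ vanishes on $K^\pm$. By (\ref{defL}), there are $\gamma^\pm\in\CO(K^\pm)$ with $\ev^*g=\rho^*\gamma^\pm$ on $\rho^{-1}K^\pm$. Since $G$ is affine and $K^+\cap K^-=\emptyset$, there is $\psi\in\CO(G)$ with
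$$\psi|_{K^+}=-\gamma^+,\qquad\psi|_{K^-}=1-\gamma^-.$$
Let $u$ be the variable that Corollary \ref{variable} attaches to $g$ and $\psi$. Part (3) of the corollary gives $f\sim(u,F)$. Part (2) gives $G(u,P_j)=G(g,P_j)$ for all $j$. Part (1) gives $\ev^*u=0$ on $\rho^{-1}K^+$ and $\ev^*u=1$ on $\rho^{-1}K^-$. Therefore
$$D(u,P_j)\subseteq\{u=0\}\ \text{ for }j\geq1,\qquad D(u,P_j)\subseteq\{u=1\}\ \text{ for }j\leq0.$$

\medskip\noindent{\it Step 4: patching.}
Let $R=k[u]$. By Lemma \ref{conductor},
$$A_u=R_u[P_j]\ \text{ for }j\geq1,\qquad A_{1-u}=R_{1-u}[P_j]\ \text{ for }j\leq0.$$
Lemma \ref{exchange}(2) and (\ref{ends}) now give
$$F\sim_{R_u}\widehat P_l\sim(x,0),\qquad F\sim_{R_{1-u}}\widehat P_{-l}\sim(x,0).$$
By Lemma \ref{finish}, $(u,F)$ is rectifiable, and hence so is $f$.
\end{proof}

\begin{corollary}
Suppose that $2N\geq3d+6$, or that $N=2d+1$ and $d\geq2$. Let $Y_1,Y_2\subseteq\BA^N$ be closed subvarieties isomorphic to $\BA^d$. Then every isomorphism $Y_1\to Y_2$ extends to an automorphism of $\BA^N$.
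\end{corollary}

\begin{proof}
A parametrization of $Y_1$ and its composite with the isomorphism are two embeddings of $\BA^d$. Both are equivalent to the linear one.
\end{proof}

\subsection{Closing Remarks}

\begin{enumerate}
\item In differential topology, Haefliger's unknotting theorem \cite{H} holds for $2N\geq3d+4$. Theorem \ref{meta} needs one more ambient dimension, while Theorem \ref{border} reaches Haefliger's bound for $d=2,3$.

\item The results above do not decide Question \ref{embQ} when $N\leq2d$ and $2N<3d+6$, nor when $(d,N)=(1,3)$. We also do not claim that the rectifying automorphisms are tame.

\item {\bf Open Problem:} Is there a constant $c$ such that every embedding $\BA^d\to\BA^N$ with $N\geq d+c$ is rectifiable? By Theorem \ref{stable}, an embedding of codimension at least six is rectifiable as soon as an automorphism moves its image into a linear subspace of codimension three.
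\end{enumerate}

\end{document}
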